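\documentclass[12pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\W}{\mathbb W}
\newcommand{\HH}{\mathbb H}
\newcommand{\F}{\mathcal F}
\newcommand{\eps}{\varepsilon}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Val}{\operatorname{Val}}
\newcommand{\Haar}{\operatorname{Haar}}
\newcommand{\ad}{\mathrm{ad}}

\begin{document}

\title[Free diffusions and microstates entropy]{Free diffusions and microstates entropy:\\ adapted drifts, overlap gaps and non-sharpness of the large deviation lower bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
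We show that free diffusions whose drift is adapted to a free Brownian filtration do not compute the large $N$ limit of matrix integrals. We construct functionals whose Gaussian matrix integral is known for every $N$ and exceeds the value of the corresponding free control problem by an arbitrarily large constant. It follows that the lower bound of Biane, Capitaine and Guionnet on microstates free entropy is not sharp, already for the image of a semicircular family under a triangular polynomial automorphism. The same method gives maximization problems over the unitary group whose value at random matrices is larger, by an unbounded factor, than their value in a free group factor.
\end{abstract}

\maketitle

\section*{Introduction}

Voiculescu defined two free entropies for a tuple of self-adjoint variables. The microstates entropy $\chi$ measures the volume of matrix approximations \cite{Vo94}, and the non-microstates entropy $\chi^*$ integrates free Fisher information along a free Brownian motion \cite{Vo98}. Computing $\chi$ amounts to finding the large deviation rate for tuples of GUE matrices. Even the existence of this rate is unknown, and $\chi$ is defined with a $\limsup$; see \cite{Vo02,Gu04}.

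The main approach to this problem is stochastic control. If $H$ is a tuple of $N\times N$ Hermitian Brownian motions, the formula of Bou\'e and Dupuis \cite{BD} reads
\begin{equation}\label{BD}
\frac1{N^2}\log\E\, e^{N^2V(H_1)}=\sup_h\E\Big[V\Big(H_1+\int_0^1h_t\,dt\Big)-\frac12\int_0^1|h_t|^2dt\Big],
\end{equation}
the supremum being over adapted drifts. There are two natural candidates for the limit, and they correspond to the two bounds of Biane, Capitaine and Guionnet \cite{BCG}. Weak solutions of free stochastic differential equations (SDEs), in arbitrary filtrations, give the upper bound $\chi\le\chi^*$. Strong solutions, whose drift is a function of the free Brownian motion, give a lower bound, written $\chi^{**}$ in \cite{Gu04}.

Time reversal connects the two. Dabrowski \cite{Da14} showed that a free Brownian motion started at any tuple, when run backwards, solves a free SDE whose drift is minus the conjugate variable. He asked whether this solution is strong, in which case the two bounds would meet. Under convexity assumptions the program succeeds \cite{Da16,Je20}, and matrix control problems converge to free ones \cite{GJNP}.

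In general the upper bound is not sharp: a tuple with $-\infty<\chi<\chi^*$ was recently constructed in \cite{OAI}; see also \cite{Je26b}. This leaves open the possibility that the lower bound is the right one. That would prove the full large deviation principle, with a rate function expressed in free probability. As far as we know, this possibility has not been decided before.

We show that it fails. Let $\Val(V)$ be the free analogue of the right side of \eqref{BD}. We allow every square integrable drift adapted to a free Brownian motion and to an arbitrary $R^\omega$-embeddable initial algebra. For each large integer $p$ we construct a functional $V$ such that, for every $N$,
$$\frac1{N^2}\log\E\, e^{N^2V(H_1)}\ \ge\ \Val(V)+\frac14\log p$$
(Theorem \ref{Laplace}). We deduce that the entropy $\chi^{\ad}$ built from these drifts, which dominates the lower bound of \cite{BCG}, satisfies
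$$\chi^{\ad}(z,x+f(z))<\chi(z,x+f(z))=\chi(z,x)$$
for a free semicircular family $(z,x)$ and a suitable tuple of polynomials $f$ (Corollary \ref{entropy}). So the obstruction is not a lack of regularity. This tuple generates a free group factor and is the large $N$ limit of a polynomial matrix model with a Gaussian partition function. Its reversed free Brownian motion is not a strong solution (Corollary \ref{reversal}).

The phenomenon also has a static form. We give noncommutative polynomials in independent Haar unitaries, GUE matrices and one further unitary $U$, whose normalized trace has maximum over $U$ at least $c\sqrt{\log p}$. The supremum of the same expression in the limiting free group factor is at most $C\sqrt{\log\log p}$ (Theorem \ref{optim}). Thus the random matrix embedding of a free group factor in a matrix ultraproduct is not existential.

The method comes from the study of algorithms for random optimization problems. The \emph{overlap gap} argument of Gamarnik and Sudan \cite{GS} runs a stable algorithm on two correlated inputs. The overlap of the outputs varies continuously with the correlation, and so it must cross a range of values that good solutions avoid. See \cite{RV} for the version with many replicas and \cite{CGPR,GJ,HS} for spin glasses. Our estimate for the forbidden range is a Franz--Parisi bound \cite{FP}, as in the work on all-or-nothing transitions \cite{NZ}. That a first order transition should obstruct sampling by diffusions was argued in \cite{GDKZ}. We observe that adapted free drifts are automatically stable, because the free Brownian filtration is continuous, and we construct a matrix model with an overlap gap. It is built from long random words in unitaries, and its geometry is close to that of Pisier's separated families of quantum expanders \cite{Pi}.

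Three limitations should be stated. We do not decide whether the $\limsup$ in the definition of $\chi$ is always a limit. We show only that the control problem above cannot supply this limit. The obstruction concerns drifts added to a standard free Brownian motion; our tuple is of course easy to sample by other means. Finally, the number of variables is large, and we do not try to reduce it.

The paper is organized as follows. Section 1.2 defines the control problem and the entropy $\chi^{\ad}$. Section 1.3 introduces replicas and their matrix approximations, and Section 1.4 collects volume estimates. Section 2 constructs the functional and proves the overlap gap, which is a statement about matrices only. Section 3 contains the applications: to the control problem in 3.1, to free entropy and time reversal in 3.2, and to maximization over unitaries in 3.3.

\section{Preliminaries}

\subsection{Terminology}
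All von Neumann algebras $(M,\tau)$ are tracial and separable. We write $\|\cdot\|$ for the operator norm and $\|x\|_2=\tau(x^*x)^{1/2}$. On $M_N(\C)$ we use the normalized trace $\tr$. For tuples we put
$$\langle x,y\rangle=\sum_j\operatorname{Re}\tau(x_j^*y_j),\qquad |x|=\langle x,x\rangle^{1/2}.$$
Taking real and imaginary parts identifies a tuple of arbitrary elements isometrically with a self-adjoint tuple of twice the length.

Let $\HH_N$ be the space of Hermitian matrices. A Hermitian Brownian motion $H$ in $\HH_N^n$ is normalized so that $\langle H_t,y\rangle$ has variance $t|y|^2/N^2$. Thus $H_1$ is a GUE tuple. Relative entropy is denoted by $D(Q\|P)$, and the Haar probability measure on a product of unitary groups by $\Haar$.

The Cayley transform $c(z)=(z+i)(z-i)^{-1}$ is applied to tuples coordinatewise. It is defined for self-adjoint $z\in L^2(M)$ and satisfies $\|c(z)-c(z')\|_2\le2\|z-z'\|_2$. A sequence of self-adjoint tuples \emph{converges in law} if the joint $*$-moments of their Cayley transforms converge.

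\subsection{Free Brownian motion and adapted drifts}
Let $B$ be an $R^\omega$-embeddable von Neumann algebra, and let $(S_t)_{t\in[0,1]}$ be an $n$-dimensional free Brownian motion free from $B$. Put $\F_t=W^*(B,S_r:r\le t)$ and let $E_t$ be the conditional expectation onto $\F_t$. This filtration is continuous: $t\mapsto E_tx$ is $\|\cdot\|_2$-continuous for each $x\in L^2(\F_1)$; see \cite{BS} and \cite[Section 1.3]{Da14}. Since $B$ may contain $L(\mathbb F_\infty)$, any amount of auxiliary free noise is allowed.

An \emph{adapted drift} is a square integrable function $h$ on $[0,1]$ such that $h_t$ is a self-adjoint $n$-tuple in $L^2(\F_t)$. We write
$$Y^h=S_1+\int_0^1h_t\,dt,\qquad \mathcal E(h)=\frac12\int_0^1|h_t|^2dt.$$
We call $h$ \emph{polynomial} if it is constant on each interval $(t_i,t_{i+1}]$ of a finite partition, with value a polynomial in elements of $B$ and in finitely many $S_r$, $r\le t_i$. Polynomial drifts are $L^2$-dense among adapted drifts.

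For a functional $V$ of self-adjoint $n$-tuples, the value of the free control problem is
$$\Val(V)=\sup_{B,\,h}\big[V(Y^h)-\mathcal E(h)\big].$$
For a bounded self-adjoint $n$-tuple $Y$, we define
$$\chi^{\ad}(Y)=\frac12|Y|^2+\frac n2\log2\pi-\inf\liminf_{j\to\infty}\mathcal E(h^{(j)}).$$
The infimum is over all sequences of adapted drifts, each with its own algebra $B$, such that $Y^{h^{(j)}}$ converges in law to $Y$. The lower bound of \cite{BCG} has this form, with drifts restricted to strong solutions of free SDEs with smooth coefficients. It is therefore at most $\chi^{\ad}$.

We normalize $\chi$ so that a standard semicircular $n$-tuple has entropy $\frac n2\log2\pi e$. With $\Phi^*$ the free Fisher information and $\tilde S$ a free Brownian motion free from $Y$,
\begin{equation}\label{chistar}
\chi^*(Y)=\frac12\int_0^\infty\Big(\frac n{1+t}-\Phi^*(Y+\tilde S_t)\Big)dt+\frac n2\log2\pi e.
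\end{equation}

\subsection{Replicas and matrix approximation}
Fix $s\in[0,1]$. By \emph{$s$-replicas} of $S$ we mean free Brownian motions $S^1,\dots,S^\ell$ which agree with $S$ up to time $s$, and whose increments after time $s$ are free from one another and from $\F_s$. Each $x\in L^2(\F_1)$ then has copies $x^1,\dots,x^\ell$. These are free with amalgamation over $\F_s$, so for any tuple $x$,
\begin{equation}\label{replica}
\langle x^a,x^b\rangle=|E_sx|^2\qquad(a\ne b).
\end{equation}
Similarly, $s$-replicas of a Hermitian Brownian motion agree up to time $s$ and have independent increments afterwards.

Consider expressions formed from finitely many elements of $B$ and finitely many $S_t$ by algebraic operations, and by applying bounded continuous functions to self-adjoint elements. We obtain their \emph{matrix versions} as follows. We replace $S$ by $H$, and we replace the elements of $B$ by uniformly bounded matrices, independent of $H$, which converge to them in $*$-moments. Such matrices exist for all $N$, and can be taken deterministic, because $B$ is embeddable.

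\begin{lemma}\label{asymp}
Fix finitely many such expressions and evaluate them at $s$-replicas. The normalized traces of products of their matrix versions converge, in probability and in $L^1$, to the corresponding traces in the free model.
\end{lemma}

\begin{proof}
For polynomials this is Voiculescu's asymptotic freeness theorem \cite{Vo91,Vo98b}, applied to the increments of the Brownian motions. The operator norm of a GUE matrix is at most $3$ with probability tending to one, and its moments are bounded uniformly in $N$. So the general case follows by polynomial approximation.
\end{proof}

\subsection{Volume estimates on the unitary group}

\begin{lemma}\label{volume}
\begin{enumerate}
\item The group $U(N)$ is covered by at most $(1+2\pi/\delta)^{N^2}$ operator norm balls of radius $\delta$.
\item Let $f_1,\dots,f_j\in\C^N$ be orthonormal and let $v_1,\dots,v_j\in\C^N$ be arbitrary. For $\rho>0$,
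$$\Haar\Big\{U:\sum_{i\le j}|Uf_i-v_i|^2\le N\rho^2\Big\}\le e^{N^2}(3\rho)^{2Nj-j^2}.$$
\item Let $z_0\in\HH_N$ and $t\ge1/2$, and let $H$ be a Hermitian Brownian motion in $\HH_N$. The law of $c(z_0+H_t)$ has a density with respect to Haar measure, whose value at $c(z)$ is at most $\big(4(1+\|z\|_2^2)\big)^{N^2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The map $h\mapsto e^{ih}$ sends $\{h\in\HH_N:\|h\|\le\pi\}$ onto $U(N)$. It is a contraction both for $\|\cdot\|$ and for $\|\cdot\|_2$. Apply the volumetric covering bound in dimension $N^2$.

(2) Given $Uf_1,\dots,Uf_{i-1}$, the vector $Uf_i$ is uniform on a unit sphere of dimension $D_i=2(N-i)+1$. A ball of radius $t$ has measure at most $(2t)^{D_i}$ on this sphere. Hence, with $b=N/\rho^2$, the conditional expectation of $e^{-b|Uf_i-v_i|^2}$ is at most
$$(4/b)^{D_i/2}\,\Gamma(1+D_i/2)\le(4D_i/b)^{D_i/2}\le(3\rho)^{D_i}.$$
Since $\sum_{i\le j}D_i=2Nj-j^2$, Markov's inequality gives the claim.

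(3) We use the volumes induced by $\|\cdot\|_2$. The Gaussian density is at most $(N^2/\pi)^{N^2/2}$. The differential of $c$ at $z$ is $h\mapsto-2i(z-i)^{-1}h(z-i)^{-1}$, with Jacobian $2^{N^2}\det(1+z^2)^{-N}$. By the proof of (1), the volume of $U(N)$ is at most that of a Euclidean ball of radius $\pi$, hence at most $(2\pi^3e/N^2)^{N^2/2}$. So the density is at most $(e\pi^2/2)^{N^2/2}\det(1+z^2)^N$. Finally $e\pi^2/2<16$ and $\det(1+z^2)\le(1+\|z\|_2^2)^N$.
\end{proof}

\section{Construction of a functional with an overlap gap}

From now on we fix
$$d=1000,\qquad\eps=10^{-3},\qquad R=\frac d2\log p,\qquad\beta^2=20R,$$
where $p$ is a sufficiently large integer. The threshold on $p$ is absolute. The constants $c,C>0$ do not depend on $p$ or $N$.

\subsection{Random words and their overlaps}
Let $g_1,\dots,g_d$ be the generators of the free group $\mathbb F_d$, and let
$$\nu=\frac12\delta_e+\frac1{4d}\sum_{j=1}^d(\delta_{g_j}+\delta_{g_j^{-1}}).$$
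For a $d$-tuple $U$ of unitaries we define
$$m(U)=\big(\nu^{*2p}(w)^{1/2}\,w(U)\big)_{w\in\operatorname{supp}\nu^{*2p}}.$$
We regard $m(U)$ as a self-adjoint $k$-tuple, where $k=2\,\#\operatorname{supp}\nu^{*2p}$. Note that $|m(U)|=1$. The \emph{overlap} of two tuples in the same algebra is
$$q(U,U')=\langle m(U),m(U')\rangle.$$

\begin{lemma}\label{words}
For all $d$-tuples of unitaries $U,U'$ in $(M,\tau)$:
\begin{enumerate}
\item $|m(U)-m(U')|\le\sqrt p\,\max_j\|U_j-U_j'\|_2$.
\item There is $y\in M$ such that
$$\|y\|\le1,\qquad\|y\|_2^2=q(U,U'),\qquad\sum_{j=1}^d\|U_jy-yU_j'\|_2^2\le\frac{2d}p.$$
\end{enumerate}
\end{lemma}

\begin{proof}
Define $Tx=\sum_g\nu(g)\,g(U)\,x\,g(U')^*$. This map is a contraction for the operator norm. On $L^2(M)$ it is self-adjoint, with $0\le T\le1$ and
$$\langle(1-T)x,x\rangle=\frac1{4d}\sum_j\|U_jx-xU_j'\|_2^2.$$
Moreover $q(U,U')=\langle T^{2p}1,1\rangle$. Since $1-T^{2p}\le2p(1-T)$, we get
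$$|m(U)-m(U')|^2=2\langle(1-T^{2p})1,1\rangle\le\frac pd\sum_j\|U_j-U_j'\|_2^2,$$
which proves (1). For (2), take $y=T^p1$ and use $(1-\lambda)\lambda^{2p}\le1/(2p)$ on $[0,1]$.
\end{proof}

\subsection{Volume of the overlap sets}
It costs entropy about $R$ to make the overlap close to $1$. The next lemma says that overlap $1/2$ already costs about $3R/4$. The reason is that the approximate intertwiner $y$ must have rank about $N/2$ or more, and half of the columns of a unitary matrix carry three quarters of its parameters.

\begin{lemma}\label{list}
For every $N$:
\begin{enumerate}
\item The group $U(N)^d$ has a Borel partition into at most $e^{(1+\eps)RN^2}$ cells, on each of which $m$ has diameter at most $\eps$.
\item For every $U'\in U(N)^d$,
$$\Haar\{U:q(U,U')\ge\tfrac12-\eps\}\le e^{-(\frac34-5\eps)RN^2}.$$
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) follows from Lemma \ref{words}(1) and Lemma \ref{volume}(1), with $\delta=\eps/(2\sqrt p)$.

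For (2), put $r=p^{-1/2}$, $\theta=\frac12-2\eps$ and $j_0=\lceil\theta N\rceil$. Choose an operator norm $r$-net of the unit ball of $M_N(\C)$ with at most $(3/r)^{2N^2}$ elements.

Suppose that $q(U,U')\ge\frac12-\eps$, and let $y$ be given by Lemma \ref{words}(2). As $\|y\|\le1$, at least $j_0$ singular values of $y$ are at least $\sqrt\eps$. Let $y_0$ be a point of the net within $r$ of $y$. Then $y_0$ has $j_0$ singular values $\sigma_i\ge\sqrt\eps/2$, and
\begin{equation}\label{inter}
\|U_jy_0-y_0U_j'\|_2\le(\sqrt{2d}+2)\,r\qquad(1\le j\le d).
\end{equation}

Now fix such a point $y_0$. Choose orthonormal families $(e_i)$ and $(f_i)$ with $y_0e_i=\sigma_if_i$ for $i\le j_0$. Then \eqref{inter} implies
$$\sum_{i\le j_0}|U_jf_i-\sigma_i^{-1}y_0U_j'e_i|^2\le N(Cr)^2\qquad(1\le j\le d).$$
The $U_j$ are independent under Haar measure. By Lemma \ref{volume}(2), this event has probability at most $C^{N^2}r^{d(2\theta-\theta^2)N^2}$. Summing over the net and using $r^d=e^{-R}$, we obtain the bound
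$$C^{N^2}\exp\big(-(2\theta-\theta^2-2/d)RN^2\big).$$
Since $2\theta-\theta^2-2/d=\frac34-4\eps-4\eps^2$, the result follows for large $p$.
\end{proof}

\subsection{The overlap gap along the tilted Brownian motion}
Let $n=d+k$. Write a self-adjoint $n$-tuple as $(z,x)$, with $z$ of length $d$ and $x$ of length $k$. We abbreviate $m(c(z))$ to $m(z)$, and $q(c(z),c(z'))$ to $q(z,z')$. Our functional is
$$V(z,x)=\beta\langle x,m(z)\rangle.$$
Let $\W$ be the law of the Hermitian Brownian motion $(Z_t,X_t)_{t\in[0,1]}$ in $\HH_N^n$. Integrating first in $X_1$ and using $|m|=1$, we find
\begin{equation}\label{exact}
\frac1{N^2}\log\E_\W\, e^{N^2V(Z_1,X_1)}=\frac{\beta^2}2\qquad\text{for every }N.
\end{equation}
Let $P$ be the probability measure on paths with density $e^{N^2(V(Z_1,X_1)-\beta^2/2)}$ with respect to $\W$. Under $P$, the process $Z$ is still a Hermitian Brownian motion.

For a probability measure $Q$ on paths, let $Q_s^{(2)}$ be the law of two paths, each of law $Q$, which agree on $[0,s]$ and are conditionally independent given this common part. Denote by $z$ and $z'$ the values of $Z_1$ on these two paths. Define the events
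$$A_s=\{|q(z,z')-\tfrac12|\le\eps\}\quad(0<s<1),\qquad A_0=\{q(z,z')\ge\tfrac12-\eps\}.$$

\begin{proposition}\label{gap}
For every $N$ and every $s\in[0,1)$, we have $P_s^{(2)}(A_s)\le5e^{-\eps RN^2}$.
\end{proposition}

\begin{proof}
Put $\lambda=s\beta^2$. Let $\gamma$ be the conditional law of $Z_1$ given $Z_s$ under $\W$. It is Gaussian, with mean $Z_s$ and variance parameter $1-s$. Set
$$L(z)=e^{N^2(\beta\langle X_s,m(z)\rangle-\lambda/2)},\qquad\mathcal Z=\int L\,d\gamma.$$
On paths up to time $s$, the measure $P$ has density $\mathcal Z$ with respect to $\W$. Given such a path, $Z_1$ has law $\mathcal Z^{-1}L\gamma$ under $P$. Therefore, for an event $A$ depending on $Z_s,X_s,z,z'$,
\begin{equation}\label{pair}
P_s^{(2)}(A)=\E_\W\iint1_A\,\frac{L(z)L(z')}{\mathcal Z}\,\gamma(dz)\gamma(dz').
\end{equation}

\smallskip\noindent\emph{Step 1: exceptional events.}
Pull back the partition of Lemma \ref{list}(1) by the Cayley transform, and let $[z]$ be the cell containing $z$. Put $R'=(1+2\eps)R$. Each of the following four events has $P_s^{(2)}$-probability at most $e^{-\eps RN^2}$:
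$$\mathcal Z<e^{-\eps RN^2},\qquad\gamma([z])<e^{-R'N^2},\qquad\gamma([z'])<e^{-R'N^2},\qquad|z'|^2>2d+4\eps R.$$
For the first, this holds because $\mathcal Z$ is the density. For the second and third, note that $(Z_s,z)$ and $(Z_s,z')$ both have the law of $(Z_s,Z_1)$ under $\W$, and sum over the cells. For the fourth, use $\E_\W e^{N^2|Z_1|^2/4}=2^{dN^2/2}$.

Let $A$ be the event $A_s$ with these four events removed. It remains to prove that $P_s^{(2)}(A)\le e^{-\eps RN^2}$.

\smallskip\noindent\emph{Step 2: lower bounds for $\mathcal Z$.}
Write $m=m(z)$ and $m'=m(z')$. Let $\bar m$ and $\bar m'$ be the $\gamma$-averages of the function $m(\cdot)$ over $[z]$ and $[z']$. They do not depend on $X_s$, and $|m-\bar m|,|m'-\bar m'|\le\eps$. Jensen's inequality on the two cells shows that, on $A$,
$$\frac{\log\mathcal Z}{N^2}\ge\max\Big\{\beta\langle X_s,\bar m\rangle-\frac\lambda2-R',\ \ \beta\langle X_s,\bar m'\rangle-\frac\lambda2-R',\ \ -\eps R\Big\}.$$
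We average these three bounds with weights $a,a,1-2a$, where $a\in[0,\frac12]$. With $v=m+m'-a\bar m-a\bar m'$, this gives on $A$
\begin{equation}\label{ratio}
\frac1{N^2}\log\frac{L(z)L(z')}{\mathcal Z}\le\beta\langle X_s,v\rangle-(1-a)\lambda+2aR'+\eps R.
\end{equation}

Under $\W$, the variable $X_s$ is independent of $Z_s$. Integrating $e^{N^2\beta\langle X_s,v\rangle}$ in $X_s$ gives $e^{N^2\lambda|v|^2/2}$. We have $|v|\le(1-a)|m+m'|+\eps$. If $s>0$, then $\frac12|m+m'|^2\le\frac32+\eps$ on $A_s$, and so
$$\tfrac12|v|^2\le\tfrac32(1-a)^2+4\eps.$$
If $s=0$, then $\lambda=0$ and no bound on $|v|$ is needed. We insert \eqref{ratio} in \eqref{pair} and keep only the conditions $q(z,z')\ge\frac12-\eps$ and $|z'|^2\le2d+4\eps R$, which do not involve $X_s$. We obtain
\begin{equation}\label{main}
P_s^{(2)}(A)\le\pi_s\exp\Big(N^2\Big[2aR'+\eps R+\lambda\big(\tfrac32(1-a)^2-(1-a)+4\eps\big)\Big]\Big),
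\end{equation}
where
$$\pi_s=\sup_{Z_s,\,z}\gamma\{z':q(z,z')\ge\tfrac12-\eps,\ |z'|^2\le2d+4\eps R\}.$$

\smallskip\noindent\emph{Step 3: the case $s\le1/2$.}
By Lemma \ref{volume}(3) and the inequality of arithmetic and geometric means, on the set $|z'|^2\le2d+4\eps R$ the image of $\gamma$ under $c$ has Haar density at most
$$\big(4(3+4\eps R/d)\big)^{dN^2}\le e^{\eps RN^2}.$$
Lemma \ref{list}(2) then gives $\pi_s\le e^{-(\frac34-6\eps)RN^2}$. Take $a=1/3$, so that $\frac32(1-a)^2=1-a$. Since $\lambda\le10R$, the logarithm of the right side of \eqref{main}, divided by $RN^2$, is at most
$$\tfrac23(1+2\eps)+\eps+40\eps-\tfrac34+6\eps\le-\tfrac1{12}+49\eps<-\eps.$$

\smallskip\noindent\emph{Step 4: the case $s>1/2$.}
Take $a=1/2$ and use $\pi_s\le1$. Since $\lambda\ge10R$, the same quantity is at most
$$1+3\eps+10(-\tfrac18+4\eps)=-\tfrac14+43\eps<-\eps.\qedhere$$
\end{proof}

\section{Applications to free entropy and to matrix optimization}

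\subsection{Adapted drifts do not compute the matrix integral}

\begin{theorem}\label{Laplace}
For all sufficiently large $p$, the functional $V$ of Section 2.3 satisfies, for every $N$,
$$\Val(V)\le\frac1{N^2}\log\E\, e^{N^2V(H_1)}-\frac14\log p.$$
\end{theorem}

\begin{proof}
By Lemma \ref{words}(1), $V$ is continuous on $L^2$-tuples. It therefore suffices to bound $V(Y^h)-\mathcal E(h)$ for a polynomial drift $h$. Write $Y^h=(z,x)$.

The function $t\mapsto|E_tm(z)|^2$ is continuous and equals $1$ at $t=1$. Let $s<1$ be the first time at which it is at least $1/2$. Either $s=0$, or $|E_sm(z)|^2=1/2$.

Let $h^N$ be the matrix version of $h$, with deterministic matrices for the elements of $B$. Let $Q$ be the law of the path $t\mapsto H_t+\int_0^th_r^N\,dr$. On each interval of the partition, this path is a Brownian motion with a constant drift determined by the past. Hence it generates the same filtration as $H$, and the Cameron--Martin formula on successive intervals gives $D(Q\|\W)=N^2\,\E\,\mathcal E(h^N)$. By the definition of $P$ and Lemma \ref{asymp},
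\begin{equation}\label{limit}
\frac{D(Q\|P)}{N^2}=\E\,\mathcal E(h^N)-\E_Q V(Z_1,X_1)+\frac{\beta^2}2\ \longrightarrow\ \mathcal E(h)-V(Y^h)+\frac{\beta^2}2.
\end{equation}

Because the filtrations agree, $Q_s^{(2)}$ is obtained by applying this drift to two $s$-replicas of $H$. By Lemma \ref{asymp} and \eqref{replica}, the overlap of the two endpoints converges in probability to $|E_sm(z)|^2$. Our choice of $s$ thus gives $Q_s^{(2)}(A_s)\to1$.

In the chain rule for $D(Q_s^{(2)}\|P_s^{(2)})$, the contribution of $[0,s]$ appears once and the conditional contribution of $[s,1]$ appears twice. Using also the data processing inequality for the event $A_s$, we get
$$2D(Q\|P)\ge D(Q_s^{(2)}\|P_s^{(2)})\ge Q_s^{(2)}(A_s)\log\frac1{P_s^{(2)}(A_s)}-\log2.$$
By Proposition \ref{gap}, the limit in \eqref{limit} is at least $\eps R/2=\frac14\log p$. We conclude by \eqref{exact}.
\end{proof}

\subsection{Consequences for free entropy and time reversal}

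\begin{corollary}\label{entropy}
For every $K>0$ there are a standard free semicircular family $(z,x)$ and a tuple $f$ of self-adjoint polynomials in $z$ such that $Y=(z,x+f(z))$ satisfies
$$\chi^{\ad}(Y)\le\chi(Y)-K,\qquad\chi(Y)=\frac n2\log2\pi e.$$
The value of $\chi(Y)$ is the same whether one uses a $\limsup$ or a $\liminf$ over matrix sizes. In particular, the lower bound of \cite{BCG} is not sharp.
\end{corollary}

\begin{proof}
Choose $p$ with $\frac14\log p\ge K+1$. Take $z$ and $x$ of lengths $d$ and $k$, and choose $f$ with $|f(z)-\beta m(z)|\le1$.

The map $(z,x)\mapsto(z,x+f(z))$ preserves Lebesgue measure on $\HH_N^n$ and has a polynomial inverse. Both maps send sufficiently good microstates to microstates, after changing the norm cutoff. This gives the value of $\chi(Y)$, for either kind of limit.

Suppose that $Y^{h^{(j)}}\to Y$ in law, with $\mathcal E(h^{(j)})$ bounded. Then $V(Y^{h^{(j)}})\to V(Y)$. Indeed, the coordinates of $Y^{h^{(j)}}$ are bounded in $L^2$. So they are approximated in $L^1$, uniformly in $j$, by continuous functions of their Cayley transforms. The entries of $m$ are bounded polynomials in the Cayley transforms and their adjoints, and the convergence follows.

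Hence $\liminf_j\mathcal E(h^{(j)})\ge V(Y)-\Val(V)$. By freeness, $V(Y)=\beta\langle f(z),m(z)\rangle$ and $|Y|^2=n+|f(z)|^2$. Theorem \ref{Laplace} and \eqref{exact} now give
\begin{align*}
\chi^{\ad}(Y)&\le\frac n2\log2\pi e+\frac12|f(z)|^2-\beta\langle f(z),m(z)\rangle+\frac{\beta^2}2-\frac14\log p\\
&=\chi(Y)+\frac12|f(z)-\beta m(z)|^2-\frac14\log p\ \le\ \chi(Y)-K.\qedhere
\end{align*}
\end{proof}

The tuple $Y$ is the large $N$ limit of the matrix model with polynomial potential $\frac12|z|^2+\frac12|x-f(z)|^2$, whose partition function is the Gaussian one.

We now return to time reversal. Let $Y_t=Y+\tilde S_t$, where $\tilde S$ is a free Brownian motion free from $Y$, and let $\xi_t$ be the tuple of conjugate variables of $Y_t$. Fix $T>0$. By \cite[Sections 2.1 and 3.1]{Da14}, the process
$$\overline S_t=Y_{T-t}-Y_T+\int_0^t\xi_{T-r}\,dr,\qquad0\le t\le T,$$
is a free Brownian motion in the filtration $\overline\F_t=W^*(Y_r:T-t\le r\le T)$. The reversed process is called a \emph{strong solution} if $\overline\F_t=W^*(Y_T,\overline S_r:r\le t)$ for all $t\le T$.

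\begin{corollary}\label{reversal}
For the tuple $Y$ of Corollary \ref{entropy}, the reversed process on $[0,T]$ is not a strong solution once $T$ is large enough.
\end{corollary}

\begin{proof}
Suppose it is strong for some $T\ge1$. Put $t(s)=1/s-1$ and $s_0=1/(1+T)$. For $s\in[s_0,1]$, the process $\widehat Y_s=sY_{t(s)}$ satisfies
$$\widehat Y_s=\widehat Y_{s_0}+W_s+\int_{s_0}^sh_r\,dr,$$
where
$$W_s=\int_{s_0}^sr\,d\overline S_{T-t(r)},\qquad h_s=Y_{t(s)}-(1+t(s))\,\xi_{t(s)}.$$
The process $W$ is a free Brownian motion on $[s_0,1]$, free from $\widehat Y_{s_0}$. It generates the same filtration as $\overline S$, after the time change. By assumption, $h$ is thus adapted to $\widehat Y_{s_0}$ and $W$. Using $\langle Y_t,\xi_t\rangle=n$, $|Y_t|^2=|Y|^2+nt$ and \eqref{chistar}, we compute
\begin{align*}
\frac12\int_{s_0}^1|h_s|^2ds&\le\frac12\int_0^\infty\frac{|Y_t-(1+t)\xi_t|^2}{(1+t)^2}\,dt\\
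&=\frac12|Y|^2+\frac n2\log2\pi-\chi^*(Y).
\end{align*}

It remains to produce the initial value. In the setting of Section 1.2, take $B=W^*(Y)$. Use the drift $0$ on $[0,s_0/2]$ and the drift $2Y-\kappa S_{s_0/2}$ on $(s_0/2,s_0]$, where $\kappa=2(1-\sqrt{1-2s_0})/s_0\le4$. This costs energy $O(s_0)$. At time $s_0$ it yields $s_0Y$ plus a free semicircular tuple of variance $s_0(1-s_0)$, which is the law of $\widehat Y_{s_0}$.

We continue on $[s_0,1]$ with the drift $h$, transported by the isomorphism which sends $\widehat Y_{s_0}$ to this tuple and $W_s$ to $S_s-S_{s_0}$. The endpoint has the law of $Y$. Since $\chi\le\chi^*$ by \cite{BCG},
$$\chi^{\ad}(Y)\ge\chi^*(Y)-O(s_0)\ge\chi(Y)-O(s_0).$$
For large $T$ this contradicts Corollary \ref{entropy}.
\end{proof}

\begin{remark}
The separation in \cite{OAI} already indicates that reversed processes cannot always be strong. Corollary \ref{entropy} says more. No choice of strong solutions, whether or not they approximate the reversed process, reaches the microstates entropy of $Y$.
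\end{remark}

\subsection{An application to maximization over unitary matrices}
We now fix $d-1$ of the unitaries in $m$ and maximize over the last one. Let $A=(A_1,\dots,A_{d-1})$ be independent Haar unitaries in $U(N)$, and let $G\in\HH_N^k$ be an independent GUE tuple. Their large $N$ limit $(\mathsf a,x)$ is a free family of Haar unitaries and semicircular elements. It generates $L(\mathbb F_{d-1+k})$.

\begin{theorem}\label{optim}
There are absolute constants $c,C>0$ such that, for all large $p$,
$$\liminf_{N\to\infty}\ \E\max_{U\in U(N)}\langle G,m(A,U)\rangle\ge c\sqrt{\log p},$$
whereas
$$\langle x,m(\mathsf a,u)\rangle\le C\sqrt{\log\log p}$$
for every $R^\omega$-embeddable $B_0$ and every unitary $u\in B_0*W^*(\mathsf a,x)$.
\end{theorem}

\begin{proof}
Call $A$ \emph{expanding} if
$$\|y-\tr y\|_2^2\le\sum_{j<d}\|A_jy-yA_j\|_2^2\qquad\text{for all }y\in M_N(\C).$$
By Hastings' theorem \cite{Ha} (see also \cite{Pi}), the norm of the map
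$$y\mapsto\frac1{2(d-1)}\sum_{j<d}(A_jyA_j^*+A_j^*yA_j)$$
on traceless matrices tends in probability to $\sqrt{2d-3}/(d-1)<1/2$. So $A$ is expanding with probability tending to one. Write $m_A(U)=m(A,U)$.

\smallskip\noindent\emph{Step 1: decay of the overlap.}
Let $A$ be expanding and let $U\ne U'$. Apply Lemma \ref{words}(2) to the tuples $(A,U)$ and $(A,U')$. It gives $\|y-\tr y\|_2\le\sqrt{2d/p}$, and therefore
$$|\tr y|\,\|U-U'\|_2\le\|Uy-yU'\|_2+2\|y-\tr y\|_2\le3\sqrt{2d/p}.$$
Since $\|y\|_2^2=|\tr y|^2+\|y-\tr y\|_2^2$ and $\|U-U'\|_2\le2$, we obtain
\begin{equation}\label{decay}
\langle m_A(U),m_A(U')\rangle\le\frac{26d}{p\,\|U-U'\|_2^2}.
\end{equation}

\smallskip\noindent\emph{Step 2: the lower bound.}
Let $r_0=\sqrt{52d/p}$, and take a maximal $r_0$-separated subset of $(U(N),\|\cdot\|_2)$. By Lemma \ref{volume}(2) with $j=N$, it has at least $(3er_0)^{-N^2}$ elements. If $A$ is expanding, \eqref{decay} shows that their images under $m_A$ are at mutual distance at least $1$. Sudakov's minoration \cite{Ve} then bounds the expected maximum, given $A$, from below by $c\sqrt{\log p}$. For all other $A$ the expected maximum is nonnegative. This proves the first assertion.

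\smallskip\noindent\emph{Step 3: replicas of a free competitor.}
Take $B=B_0*W^*(\mathsf a)$, and realize $x$ as $S_1$ for a $k$-dimensional free Brownian motion $S$. By density we may assume that $u=e^{ih}$, where $h$ is a self-adjoint polynomial in $\mathsf a$, $x$ and elements of $B_0$. Put
$$\ell=\lceil\log p\rceil,\qquad\rho=\sqrt{\ell/p}.$$
By \eqref{replica}, two $s$-replicas of $u$ are at squared distance $2\|u-E_su\|_2^2$. This is a continuous function of $s$ which vanishes at $s=1$. Let $s$ be the first time at which it is at most $\rho^2$. Either $s=0$, or it equals $\rho^2$.

Form the matrix versions $(G^a,U^a)$, $1\le a\le\ell$, of $\ell$ such replicas of $(x,u)$. We use $A$ in place of $\mathsf a$, and deterministic matrices for the elements of $B_0$. Let $\mathcal P$ be the set of $(U^1,\dots,U^\ell)\in U(N)^\ell$ such that
$$\|U^a-U^1\|_2\le2\rho,\qquad s\,\langle m_A(U^a),m_A(U^b)\rangle\le\frac{104d}\ell\quad(a\ne b).$$
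By Lemma \ref{asymp} and \eqref{decay}, our matrices belong to $\mathcal P$ with probability tending to one. Moreover, the quantity
$$g(U^1,\dots,U^\ell)=\frac1\ell\sum_{a=1}^\ell\langle G^a,m_A(U^a)\rangle$$
converges in probability to $\langle x,m(\mathsf a,u)\rangle$ when evaluated at these matrices.

\smallskip\noindent\emph{Step 4: the upper bound.}
Given $A$, we regard $g$ as a centered Gaussian process on $\mathcal P$. For $a\ne b$, the covariance of $\langle G^a,v\rangle$ and $\langle G^b,v'\rangle$ is $s\langle v,v'\rangle/N^2$. Hence the variance of $g$ is at most $C/(\ell N^2)$ on $\mathcal P$. By Lemma \ref{words}(1), the canonical metric of $Ng$ is dominated by
$$\sqrt p\,\max_a\|U^a-U'^a\|_2.$$

To cover $\mathcal P$ in this metric at a scale $\delta\le1$, we cover $U^1$ in the unit ball of $(M_N(\C),\|\cdot\|_2)$, and each difference $U^a-U^1$ in the ball of radius $2\rho$. The logarithm of the covering number is thus at most
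$$2N^2\log\frac{C\sqrt p}\delta+2N^2\ell\log\frac{C\sqrt\ell}\delta\ \le\ CN^2\ell\log\frac{C\ell}\delta.$$
Dudley's inequality \cite{Ve} gives
$$\E\Big[\sup_{\mathcal P}g\ \Big|\ A\Big]\le C\int_0^{C/\sqrt\ell}\sqrt{\ell\log(C\ell/\delta)}\,d\delta\le C\sqrt{\log\ell}.$$
By Gaussian concentration, $\sup_{\mathcal P}g$ exceeds this bound by more than $1$ with probability tending to zero. Together with Step 3, this proves the second assertion.
\end{proof}

\begin{remark}
By concentration of measure for $A$ and $G$ and the Borel--Cantelli lemma, the lower bound in Theorem \ref{optim} also holds almost surely. Hence, almost surely, the embedding
$$L(\mathbb F_{d-1+k})\longrightarrow\prod_{N\to\omega}M_N(\C),\qquad(\mathsf a,x)\longmapsto(A,G),$$
does not preserve the supremum over $u$ of $\langle x,m(\mathsf a,u)\rangle$. In the language of continuous logic, this embedding is not existential. Thus suprema over matrices, such as those in the formulas of \cite{Je26a}, cannot in general be evaluated in the algebra generated by the limiting variables and free noise.
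\end{remark}

\begin{thebibliography}{CGPR19}

\bibitem[BCG03]{BCG} P. Biane, M. Capitaine and A. Guionnet, \emph{Large deviation bounds for matrix Brownian motion}, Invent. Math. 152 (2003).

\bibitem[BS98]{BS} P. Biane and R. Speicher, \emph{Stochastic calculus with respect to free Brownian motion and analysis on Wigner space}, Probab. Theory Related Fields 112 (1998).

\bibitem[BD98]{BD} M. Bou\'e and P. Dupuis, \emph{A variational representation for certain functionals of Brownian motion}, Ann. Probab. 26 (1998).

\bibitem[CGPR19]{CGPR} W.-K. Chen, D. Gamarnik, D. Panchenko and M. Rahman, \emph{Suboptimality of local algorithms for a class of max-cut problems}, Ann. Probab. 47 (2019).

\bibitem[Da14]{Da14} Y. Dabrowski, \emph{Time reversal of free diffusions I: Reversed Brownian motion, reversed SDE and first order regularity of conjugate variables}, arXiv:1402.4774.

\bibitem[Da16]{Da16} Y. Dabrowski, \emph{A Laplace principle for Hermitian Brownian motion and free entropy I: the convex functional case}, arXiv:1604.06420.

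\bibitem[FP95]{FP} S. Franz and G. Parisi, \emph{Recipes for metastable states in spin glasses}, J. Physique I 5 (1995).

\bibitem[GJ21]{GJ} D. Gamarnik and A. Jagannath, \emph{The overlap gap property and approximate message passing algorithms for $p$-spin models}, Ann. Probab. 49 (2021).

\bibitem[GS17]{GS} D. Gamarnik and M. Sudan, \emph{Limits of local algorithms over sparse random graphs}, Ann. Probab. 45 (2017).

\bibitem[GJNP25]{GJNP} W. Gangbo, D. Jekel, K. Nam and A. Z. Palmer, \emph{Large $n$-limit of matrix control problems and non-commutative controls}, preprint, 2025.

\bibitem[GDKZ24]{GDKZ} D. Ghio, Y. Dandi, F. Krzakala and L. Zdeborov\'a, \emph{Sampling with flows, diffusion, and autoregressive neural networks from a spin-glass perspective}, Proc. Natl. Acad. Sci. USA 121 (2024).

\bibitem[Gu04]{Gu04} A. Guionnet, \emph{Large deviations and stochastic calculus for large random matrices}, Probab. Surv. 1 (2004).

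\bibitem[Ha07]{Ha} M. B. Hastings, \emph{Random unitaries give quantum expanders}, Phys. Rev. A 76 (2007).

\bibitem[HS25]{HS} B. Huang and M. Sellke, \emph{Tight Lipschitz hardness for optimizing mean field spin glasses}, Comm. Pure Appl. Math. 78 (2025).

\bibitem[Je20]{Je20} D. Jekel, \emph{An elementary approach to free entropy theory for convex potentials}, Anal. PDE 13 (2020).

\bibitem[Je26a]{Je26a} D. Jekel, \emph{Free information geometry and the model theory of noncommutative stochastic processes}, arXiv:2604.12212.

\bibitem[Je26b]{Je26b} D. Jekel, \emph{On counterexamples to the unification of free entropy}, arXiv:2610.27243.

\bibitem[NZ20]{NZ} J. Niles-Weed and I. Zadik, \emph{The all-or-nothing phenomenon in sparse tensor PCA}, Advances in Neural Information Processing Systems 33 (2020).

\bibitem[OAI26]{OAI} OpenAI, \emph{A finite-entropy separation of microstates and nonmicrostates free entropy}, preprint, 2026, github.com/openai/math.

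\bibitem[Pi14]{Pi} G. Pisier, \emph{Quantum expanders and geometry of operator spaces}, J. Eur. Math. Soc. 16 (2014).

\bibitem[RV17]{RV} M. Rahman and B. Vir\'ag, \emph{Local algorithms for independent sets are half-optimal}, Ann. Probab. 45 (2017).

\bibitem[Ve18]{Ve} R. Vershynin, \emph{High-Dimensional Probability}, Cambridge University Press, 2018.

\bibitem[Vo91]{Vo91} D. Voiculescu, \emph{Limit laws for random matrices and free products}, Invent. Math. 104 (1991).

\bibitem[Vo94]{Vo94} D. Voiculescu, \emph{The analogues of entropy and of Fisher's information measure in free probability theory, II}, Invent. Math. 118 (1994).

\bibitem[Vo98a]{Vo98} D. Voiculescu, \emph{The analogues of entropy and of Fisher's information measure in free probability theory, V}, Invent. Math. 132 (1998).

\bibitem[Vo98b]{Vo98b} D. Voiculescu, \emph{A strengthened asymptotic freeness result for random matrices with applications to free entropy}, Internat. Math. Res. Notices (1998), no. 1.

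\bibitem[Vo02]{Vo02} D. Voiculescu, \emph{Free entropy}, Bull. London Math. Soc. 34 (2002).

\end{thebibliography}

\end{document}
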